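\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\mn}[1]{\lVert #1\rVert_{\times}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}

\title{The sum--product exponent of the reals is at least $4/3+4/383$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite set $A\subset\R$ satisfies
$|A+A|^{658}|AA|^{491}\gg_\eps|A|^{1544-\eps}$. Hence
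\[
 \max\{|A+A|,|AA|\}\gg_\eps |A|^{\frac43+\frac4{383}-\eps}.
\]
The best previous exponent was $\frac43+\frac1{303}$. The main new step is a
direct bound for the coincidences between vector sums in Solymosi's
construction. Modulo dilations, these coincidences are solutions of a M\"obius
relation between two ratios of $A$, and we count them by the
Szemer\'edi--Trotter theorem.
\end{abstract}

\maketitle

\section{Introduction}

The sum--product problem of Erd\H os and Szemer\'edi \cite{ES}, posed over the
reals, asks for which exponents $\gamma$ the bound
$\max\{|A+A|,|AA|\}\gg_\eps|A|^{\gamma-\eps}$ holds for all finite
$A\subset\R$. Elekes \cite{El} obtained $\gamma=5/4$. Solymosi \cite{So}
obtained $\gamma=4/3$ by proving that
\begin{equation}\label{eq:sol}
 |A+A|^2|AA|\gg |A|^4/\log|A|
\end{equation}
for finite sets $A$ of at least two positive reals. Konyagin and Shkredov
\cite{KS1} were the first to reach $\gamma=4/3+c$ with $c>0$. The later values
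of $c$ are as follows.
\begin{center}
\begin{tabular}{lll}
 & $c$ & $4/3+c$\\ \hline
Konyagin--Shkredov \cite{KS2} & $5/9813$ & $1.33384\ldots$\\
Rudnev--Shkredov--Stevens \cite{RSS} & $1/1509$ & $1.33399\ldots$\\
Shakan \cite{Sha} & $5/5277$ & $1.33428\ldots$\\
Rudnev--Stevens \cite{RS} & $2/1167$ & $1.33504\ldots$\\
Bloom \cite{Bl} & $2/951$ & $1.33543\ldots$\\
Cushman \cite{Cu} & $10/4407$ & $1.33560\ldots$\\
Zhang--Wang--Zeng \cite{ZWZ} & $1/303$ & $1.33663\ldots$\\
this paper & $4/383$ & $1.34377\ldots$
\end{tabular}
\end{center}
To our knowledge, the exponent $135/101=4/3+1/303$ of \cite{ZWZ} was the best
known. It comes from the inequality
$|A+A|^{301}|AA|^{204}\ge|A|^{675-o(1)}$. In the other direction, Bloom, Sawin,
Schildkraut and Zhelezov \cite{BSSZ} showed that $\gamma=2$ is impossible, and
\cite{ZZW} gives $\gamma\le1.95835$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and every nonempty finite set $A\subset\R$,
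\begin{equation}\label{eq:main}
 |A+A|^{658}\,|AA|^{491}\gg_\eps|A|^{1544-\eps}.
\end{equation}
In particular,
\[
 \max\{|A+A|,|AA|\}\gg_\eps|A|^{\frac{1544}{1149}-\eps}
 =|A|^{\frac43+\frac4{383}-\eps}.
\]
\end{theorem}

This more than triples the known gain over $4/3$. It also improves the mixed
inequality of \cite{ZWZ} for all relative sizes of $A+A$ and $AA$. Indeed,
multiplying \eqref{eq:main} to the power $107/324$ by \eqref{eq:sol} to the
power $13559/324$ gives $|A+A|^{301}|AA|^{204}\gg|A|^{677}$.

\subsection*{The idea}
This paragraph is only motivation. Suppose that $|A|=n$, that
$|A+A|\approx|AA|\approx n^{4/3}$, and that $A\times A$ is covered by $n^{4/3}$
rays from the origin with $\tau=n^{2/3}$ points each. Konyagin and Shkredov
observed that there must then be quadruples of nearby rays carrying about
$\tau^2$ nontrivial solutions of $x_1+x_2=x_3+x_4$. Let $a_i$ be the first
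coordinate of $x_i$. Comparing the slopes of the two sides gives
\[
 a_3/a_4=\varphi(a_1/a_2),
\]
where $\varphi$ is a M\"obius map depending only on the four rays. If few of
the solutions are dilates of one another, then $a_1/a_2$ takes about
$\tau^2=n^{4/3}$ values. But if the ratios of $A$ behave like a multiplicative
group of size $n^{4/3}$, then the Szemer\'edi--Trotter theorem allows only
$(n^{4/3})^{2/3}$ values. This is a contradiction with a factor $n^{4/9}$ to
spare.

\subsection*{What is new and what is borrowed}
The proof consists of three new propositions.
Proposition~\ref{prop:bunch} shows that a bunch of rays with small sumset has a
large subset in which few pairs of points are dilates of one another. In terms
of the excess $N$ in Solymosi's inequality it loses $N^{14/3}$, where the
corresponding step of \cite{RS} loses $N^8$.
Proposition~\ref{prop:collision} is the count of coincidences just described.
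Proposition~\ref{prop:step} constructs a set that plays the role of the
multiplicative group. This leads to a self-improving inequality for a
fractional multiplicative energy.

We use the rays of Solymosi \cite{So} and the bunches of Konyagin and Shkredov
\cite{KS1,KS2}. Lemma~\ref{lem:conv} is a weighted form of the ``few sums, many
products'' principle of Elekes and Ruzsa \cite{ER}, proved as in
\cite[Lemma~3]{RS}. Lemma~\ref{lem:mobius} is the convexity argument of Elekes,
Nathanson and Ruzsa \cite{ENR}. Dividing a linear relation by one of its terms
in order to exploit multiplicative structure is a familiar device; see for
example \cite{Shk}. Proposition~\ref{prop:step} builds on the way the
Katz--Koester inclusion \cite{KK} is used in \cite{RS}, and
Lemma~\ref{lem:reg} is a regularisation in the spirit of \cite{RShS}. Unlike
\cite{Bl,Cu,ZWZ}, we do not use lower bounds for sumsets in terms of third
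additive energies. The only results we quote are \eqref{eq:sol} and
Theorem~\ref{thm:ST}.

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:structure} we fix a finite set
$A\subset(0,\infty)$ and write
\[
 n=|A|\ge3,\qquad S=|A+A|,\qquad \Pi=|AA|.
\]
We assume that
\begin{equation}\label{eq:standing}
 S\ge n^{5/4}.
\end{equation}
The opposite case will follow at once from \eqref{eq:sol}. The notation
$X\ll Y$ means $X\le CY$, and $X\lesssim Y$ means $X\le C(\log n)^CY$, with $C$
an absolute constant.

For a finite set $B\subset(0,\infty)$ put
\[
 r_B(t)=\#\{(a,b)\in B^2:a/b=t\},\qquad E_q(B)=\sum_t r_B(t)^q .
\]
Thus $r_B(t)=r_B(1/t)$, and $E_2(B)$ is the number of solutions of $ab=cd$ in
$B$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
 E_2(B)\ge|B|^4/\Pi\qquad(B\subset A).
\end{equation}

\begin{theorem}[Szemer\'edi--Trotter \cite{ST}; see \cite{Sz} for curves]
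\label{thm:ST}
Consider $p$ points and $l$ simple curves in the plane, such that any two of
the curves have at most one common point. Then the number of incidences is
$\ll(pl)^{2/3}+p+l$. In particular, for $t\ge2$, the number of lines containing
at least $t$ of the points is $\ll p^2/t^3+p/t$.
\end{theorem}

\begin{lemma}\label{lem:reg}
Let $X_0$ be a nonempty finite set. Let $\Psi$ be a function on its subsets
with $\Psi(\varnothing)=0$ and $1\le\Psi(X)\le n^{10}$ for $X\ne\varnothing$.
Then there is $X\subset X_0$ with $|X|\ge|X_0|/2$ such that
\[
 \Psi(X)-\Psi(X\setminus\{x\})\lesssim\Psi(X)/|X|\qquad\text{for all }x\in X.
\]
\end{lemma}

\begin{proof}
Let $p=\lceil10\log_2n\rceil$, and choose a nonempty $X$ minimising
$\Psi(X)/|X|^p$. Comparison with $X_0$ gives
$(|X_0|/|X|)^p\le n^{10}\le2^p$. Comparison with $X\setminus\{x\}$ gives
$\Psi(X\setminus\{x\})\ge(1-1/|X|)^p\Psi(X)\ge(1-p/|X|)\Psi(X)$, which also
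holds when $|X|=1$.
\end{proof}

A \emph{ray} is a set $\{sx:s>0\}$ with $x\ne0$. For a finitely supported real
function $g$ on $\R$ or $\R^2$, define
\[
 \mn g=\Bigg(\sum_{s>0}\Big(\sum_{x\ne0}g(x)g(sx)\Big)^2\Bigg)^{1/4}.
\]
For a finite set $U$ write $\mn U=\mn{\ind_U}$. If $0\notin U$, then
\begin{equation}\label{eq:normset}
 \mn U^4=\#\{(x,y,s):\ s>0,\ \ x,y,sx,sy\in U\}.
\end{equation}
The notation $\|f\|_p$ is reserved for the usual $\ell^p$ norm, and $f*h$
denotes additive convolution.

\begin{lemma}\label{lem:norm}
The function $\mn\cdot$ is a seminorm, and $0\le g\le h$ implies
$\mn g\le\mn h$. If no ray meets the supports of two of the functions $g_i$,
then
\begin{equation}\label{eq:orth}
 \mn{\textstyle\sum_ig_i}^2\le\sum_i\mn{g_i}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Monotonicity is clear. Given finitely many functions, choose a point $e_\ell$
on each ray $\ell$ meeting their supports. Choose a finitely generated group
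$\Gamma\subset(0,\infty)$ such that the sets $\Gamma e_\ell$ cover these
supports, apart from the origin. For a character $\chi$ of $\Gamma$ put
$\widehat g_\ell(\chi)=\sum_{s\in\Gamma}g(se_\ell)\chi(s)$. Parseval's identity
gives $\mn g^4=\int(\sum_\ell|\widehat g_\ell(\chi)|^2)^2\,d\chi$. So $\mn g$
is an $L^4(\ell^2)$ norm of a linear image of $g$, and the triangle inequality
follows.

Under the last hypothesis, $g=\sum_ig_i$ satisfies
$\sum_{x\ne0}g(x)g(sx)=\sum_i\sum_{x\ne0}g_i(x)g_i(sx)$. Then \eqref{eq:orth}
is the triangle inequality in $\ell^2$ with respect to $s$.
\end{proof}

\begin{lemma}\label{lem:conv}
If $f,h:\R\to\Z_{\ge0}$ satisfy $\|f\|_1,\|h\|_1\le n^4$, then
$\mn{f*h}\lesssim\|f\|_{4/3}\|h\|_{4/3}$.
\end{lemma}

\begin{proof}
Split $f$ and $h$ into $O(\log n)$ dyadic level sets. By Lemma~\ref{lem:norm}
it suffices to prove $\mn{\ind_X*\ind_Y}^4\lesssim|X|^3|Y|^3$ for sets $X,Y$ of
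size at most $n^4$.

Let $F=\ind_X*\ind_Y$ and $Z=((-X)\times(-Y))\cup(Y\times X)$. The sum
$\sum_{z\ne0}F(z)F(sz)$ counts the solutions of $x'+y'=s(x+y)\ne0$ with
$x,x'\in X$ and $y,y'\in Y$. A solution is determined by the two distinct
points $(-x,-y')$ and $(y,x')$ of $Z$, and these span a line of slope $s$. Let
$m(p,s)$ be the number of points of $Z\setminus\{p\}$ on the line through $p$
of slope $s$. By Cauchy--Schwarz,
\[
 \mn F^4\le\sum_{s>0}\Big(\sum_{p\in Z}m(p,s)\Big)^2
 \le|Z|\sum_{s>0}\sum_{p\in Z}m(p,s)^2\le|Z|\sum_\ell|\ell\cap Z|^3 .
\]
Here $\ell$ runs over the lines of positive slope containing at least two
points of $Z$. Each such line contains at most
$2\min\{|X|,|Y|\}\le2|Z|^{1/2}$ points of $Z$. For $2\le t\le2|Z|^{1/2}$,
Theorem~\ref{thm:ST} shows that $O(|Z|^2/t^3)$ lines contain at least $t$
points. Summing over dyadic $t$ gives $\mn F^4\lesssim|Z|^3\le8|X|^3|Y|^3$.
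\end{proof}

\begin{lemma}\label{lem:mobius}
Let $W\subset(0,\infty)$ be finite, and let $\varphi$ be a real M\"obius map
with $\varphi(\{0,\infty\})\ne\{0,\infty\}$. Then
\[
 \sum_{t>0}r_W(t)\,r_W(\varphi(t))\ll|W|^{8/3},
\]
with an absolute implied constant. Here $r_W$ is zero outside $(0,\infty)$.
\end{lemma}

\begin{proof}
Write $\varphi(t)=(at+b)/(ct+d)$ with $ad-bc\ne0$. If $ac=bd=0$, then
$\varphi(t)$ is a constant multiple of $t$ or of $1/t$, which is excluded. So
the derivative of $act+bd/t$ has at most one positive zero. Delete this zero,
and the zero and the pole of $\varphi$, from $(0,\infty)$. The deleted points
contribute at most $3|W|^2$ to the sum. At most four open intervals remain, and
$\varphi$ has constant sign on each.

Consider one such interval $J$ on which $\varphi>0$. On $\log J$, the function
$\xi(x)=\log\varphi(e^x)$ has derivative
\[
 \xi'(x)=\frac{ad-bc}{act+(ad+bc)+bd/t},\qquad t=e^x,
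\]
which is strictly monotone. Therefore $\xi(x)-\xi(x-u)$ is strictly monotone on
its interval of definition for every $u\ne0$. It follows that translates of the
graph of $\xi$ by distinct vectors have at most one common point.

The contribution of $J$ to the sum is the number of $(u,v,u',v')\in W^4$ with
$u/v\in J$ and $u'/v'=\varphi(u/v)$. This condition says that the point
$(\log u,\log u')$ lies on the translate of the graph by $(\log v,\log v')$.
Apply Theorem~\ref{thm:ST} with $|W|^2$ points and $|W|^2$ curves.
\end{proof}

\section{Bunches of rays with small sumset}\label{sec:bunch}

For positive integers $L$ and $\tau$, an \emph{$(L,\tau)$-fan} is a subset of
$A\times A$ consisting of exactly $\tau$ points on each of $L$ distinct rays.

\begin{proposition}\label{prop:bunch}
There is $\Lambda=\Lambda(n)$ with $8\le\Lambda\lesssim1$ such that the
following holds. Let $k\ge16$, and let $U$ be a $(k,\tau)$-fan with
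\[
 |U+U|\le k^{7/4}\tau^2/\Lambda .
\]
Then there is $U'\subset U$ with $|U'|\ge k\tau/2$ and
$\mn{U'}^2\lesssim k^{7/4}|U'|$.
\end{proposition}

\begin{proof}
No implied constant in this proof depends on $\Lambda$. Put
$\delta=\tau^{1/2}k^{-3/8}$.

\smallskip
\noindent\textbf{Claim.} \emph{If $\Lambda=C(\log n)^C$ with $C$ a large enough
absolute constant, then every $U_0\subset U$ with $|U_0|\ge k\tau/2$ supports a
function $g\ge0$ with $\|g\|_1>\delta\mn g$.}
\smallskip

We first deduce the proposition from the claim. List the values of $g$ as
$g_1\ge g_2\ge\cdots$. Since $\sum_{i\le n^2}1/i\lesssim1$, there is $i$ with
$ig_i\gtrsim\|g\|_1$. The set $Z$ of the first $i$ points satisfies
$g_i\mn Z\le\mn g<\|g\|_1/\delta$, so $\mn Z\lesssim|Z|/\delta$. Starting from
$U$, remove such nonempty sets $Z$ one after another until fewer than $k\tau/2$
points remain. Let $U'$ be the union of the removed sets. The triangle
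inequality gives $\mn{U'}\lesssim|U'|/\delta$. Hence
$\mn{U'}^2\lesssim|U'|k\tau/\delta^2=k^{7/4}|U'|$, as required.

To prove the claim, suppose to the contrary that
\begin{equation}\label{eq:H}
 \|g\|_1\le\delta\mn g\qquad\text{for all $g\ge0$ supported on }U_0 .
\end{equation}

\smallskip
\noindent\emph{Step 1: regularisation.}
Let $X\subset U_0$ and $x,q\in X$. If $x$ and $q$ lie on different rays, put
$\mu_X(x,q)=|X\cap(x+\R q)|$. Otherwise put $\mu_X(x,q)=1$. A line that misses
the origin meets each ray at most once, so $1\le\mu_X\le k$. Apply
Lemma~\ref{lem:reg} to
\[
 \Psi(X)=\sum_{x,q\in X}\mu_X(x,q)^{1/3}.
\]
Fix the resulting set $X$, so that $k\tau/4\le|X|\le k\tau$, and put
$\psi=\Psi(X)/|X|^2\ge1$. Deleting a point of $X$ cannot increase $\mu_X$. So
there is $1\le\Lambda_0\lesssim1$ such that the terms of $\Psi(X)$ involving
any one given point sum to at most $\Lambda_0\psi|X|$.

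Index the rays by $j$. Let $\lambda_j$ be the slope of ray $j$, and let $X_j$
be the set of points of $X$ on it. Call $j$ \emph{heavy} if
$|X_j|\ge\tau/(16\Lambda_0)$. Define $\pi_j(a,b)=b-\lambda_ja$ and
\[
 f_j(y)=\#\{x\in X:\pi_j(x)=y\}\quad(y\ne0),\qquad f_j(0)=0 .
\]
If $q\in X_j$ and $x\in X\setminus X_j$, then $\mu_X(x,q)=f_j(\pi_j(x))$.
Fixing first $q$ and then $x$, we obtain
\begin{align}
 \|f_j\|_{4/3}^{4/3}=\sum_{x\in X}f_j(\pi_j(x))^{1/3}&\lesssim\psi k\tau
 &&\text{for every heavy }j,\label{eq:col}\\
 \sum_{i\text{ heavy}}f_i(\pi_i(x))^{1/3}&\lesssim\psi k
 &&\text{for every }x\in X.\label{eq:row}
\end{align}

Call $(x,q)\in X^2$ \emph{admissible} if $x$ and $q$ lie on distinct heavy
rays. At most $|X|/(4\Lambda_0)$ points of $X$ lie on rays that are not heavy.
At most $\tau|X|\le|X|^2/4$ pairs lie on a common ray. Hence there are at least
$|X|^2/4$ admissible pairs, and they contribute at least half of $\Psi(X)$.
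From now on $i$ and $j$ range over heavy rays only.

\smallskip
\noindent\emph{Step 2: a family of pairs.}
We choose parameters $\mu\in[1,k]$ and $\theta>0$, and let $\cP$ be the set of
admissible pairs with $\mu_X(x,q)\ge\mu$.
\begin{itemize}
\item \emph{Case 1: $\psi\le k^{1/12}$.} Take $\mu=\theta=1$.
\item \emph{Case 2: $\psi>k^{1/12}$.} By dyadic pigeonholing choose $\mu$ with
$|\cP|\mu^{1/3}\gtrsim\Psi(X)$, and put $\theta=\psi\mu^{-1/3}$. Since
$\mu\le k$, we have $\theta\ge k^{-1/4}$.
\end{itemize}
We have $\cP=\bigcup_jY_j\times X_j$, where $Y_j$ is the set of points $x\in X$
that lie on a heavy ray and satisfy $f_j(\pi_j(x))\ge\mu$. In both cases
\begin{equation}\label{eq:Psize}
 |Y_j|\lesssim\theta k\tau,\qquad
 \theta k^2\tau^2\lesssim|\cP|\lesssim\theta k^2\tau^2 .
\end{equation}
In Case 2 the bound for $|Y_j|$ follows from \eqref{eq:col}.

Put
\[
 \rho=\frac{|\cP|}{2|X+X|}\gtrsim\Lambda\theta k^{1/4}.
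\]
Let $\cP'$ consist of the pairs in $\cP$ whose sum has at least $\rho$
representations $x_1+x_2$ with $(x_1,x_2)\in X^2$. Then $|\cP'|\ge|\cP|/2$.
Define
\[
 V_j=\{x+q:(x,q)\in\cP',\ q\in X_j\},\qquad I=\sum_j|V_j| .
\]
We shall prove incompatible upper and lower bounds for $I$.

\smallskip
\noindent\emph{Step 3: an upper bound for $I$.}
Fix $j$ and let $h=f_j*f_j$. Define
$g(x)=h(\pi_j(x))f_j(\pi_j(x))^{-1/2}$ on $X\setminus X_j$, and $g=0$
elsewhere. For $y\ne0$ and $s>0$, the number of $x\in X$ with $\pi_j(x)=y$ and
$sx\in X$ is at most $\min\{f_j(y),f_j(sy)\}\le(f_j(y)f_j(sy))^{1/2}$. Thus
$\sum_xg(x)g(sx)\le\sum_{y\ne0}h(y)h(sy)$, and so $\mn g\le\mn h$. Also
$\|g\|_1=\sum_yf_j(y)^{1/2}h(y)$. By \eqref{eq:H}, Lemma~\ref{lem:conv} and
\eqref{eq:col},
\begin{equation}\label{eq:three}
 \sum_{y:\,f_j(y)\ge\mu}(f_j*f_j)(y)
 \le\mu^{-1/2}\delta\mn{f_j*f_j}
 \lesssim\mu^{-1/2}\delta(\psi k\tau)^{3/2}.
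\end{equation}

Now count the triples $(j,x_1,x_2)$ with $x_1,x_2\in X\setminus X_j$ and
$x_1+x_2\in V_j$. Suppose that $v\in X+X$ lies in exactly $d\ge1$ of the sets
$V_j$. It has at least $\rho$ representations $x_1+x_2$, and each of them gives
a triple for at least $d-2$ values of $j$. So there are at least
$\rho(I-2|X+X|)$ triples.

On the other hand, every triple has $\pi_j(x_1)+\pi_j(x_2)\in\pi_j(Y_j)$, and
$f_j\ge\mu$ on $\pi_j(Y_j)$. So the number of triples with a given $j$ is at
most the left side of \eqref{eq:three}. Summing over $j$ gives
$\rho(I-2|X+X|)\lesssim k^{17/8}\tau^2\psi^{3/2}\mu^{-1/2}$. Therefore
\begin{equation}\label{eq:Iupper}
 \frac I{k^2\tau^2}\lesssim
 \frac1\Lambda\Big(k^{-1/4}+k^{-1/8}\,\frac{\psi^{3/2}}{\theta\mu^{1/2}}\Big).
\end{equation}

\smallskip
\noindent\emph{Step 4: a lower bound for $I$.}
We use a different function $g$. For $q\in X_j$, let $g(q)$ be the number of
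solutions of
\[
 x+q=x'+q',\qquad x,x'\in Y_j,\quad x\ne x',\quad q'\in X_j ,
\]
and let $g=0$ at all other points. The map $(x,q)\mapsto(j,x+q)$, where
$q\in X_j$, takes $I$ values on $\cP'$. By Cauchy--Schwarz,
\begin{equation}\label{eq:ICS}
 |\cP'|^2\le I\,(|\cP|+\|g\|_1).
\end{equation}

For real $d\ne0$ let $c_j(d)$ be the number of pairs $(x,x')\in Y_j^2$ with
$x'-x=(d,\lambda_jd)$, and let $c_j(0)=0$. Let $A_j$ be the set of first
coordinates of $X_j$. Then $g(a,\lambda_ja)=(c_j*\ind_{A_j})(a)$ for
$a\in A_j$. By Lemma~\ref{lem:conv},
\begin{equation}\label{eq:gj}
 \mn{g\ind_{X_j}}\lesssim\tau^{3/4}\|c_j\|_{4/3}.
\end{equation}

Write $c_j=\sum_{i\ne j}c_{ji}$, where $c_{ji}$ counts only the pairs with
$x'\in X_i$. Every pair counted by $c_{ji}(d)$ has
$\pi_i(x)=(\lambda_i-\lambda_j)d\ne0$. Hence $c_{ji}(d)\le f_i(\pi_i(x))$ for
each such pair. Moreover, given $j$, $i$ and $x\in Y_j$, there is at most one
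possible $x'$, namely the intersection of ray $i$ with the line of slope
$\lambda_j$ through $x$. By H\"older's inequality, \eqref{eq:row} and
\eqref{eq:Psize},
\[
 \|c_j\|_{4/3}^{4/3}\le k^{1/3}\sum_{i,d}c_{ji}(d)^{4/3}
 \le k^{1/3}\sum_{x\in Y_j}\sum_if_i(\pi_i(x))^{1/3}
 \lesssim k^{7/3}\theta\psi\tau .
\]
Together with \eqref{eq:H}, \eqref{eq:orth} and \eqref{eq:gj}, this gives
\[
 \|g\|_1\le\delta\mn g
 \lesssim\delta\,k^{1/2}\tau^{3/4}\,k^{7/4}(\theta\psi\tau)^{3/4}
 =k^{-1/8}(\theta\psi)^{3/4}\,k^2\tau^2 .
\]
So \eqref{eq:ICS} and \eqref{eq:Psize} imply
\begin{equation}\label{eq:Ilower}
 \frac I{k^2\tau^2}\gtrsim\frac{\theta^2}{\theta+k^{-1/8}(\theta\psi)^{3/4}} .
\end{equation}

\smallskip
\noindent\emph{Step 5: comparison.}
In Case 1 we have $\theta=\mu=1$ and $\psi\le k^{1/12}$. The right side of
\eqref{eq:Iupper} is then at most $2/\Lambda$, and the right side of
\eqref{eq:Ilower} is at least $1/2$.

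In Case 2 we have $\psi=\theta\mu^{1/3}\le\theta k^{1/3}$ and
$\theta\ge k^{-1/4}$. The right side of \eqref{eq:Iupper} equals
\[
 \Lambda^{-1}\big(k^{-1/4}+k^{-1/8}\theta^{1/2}\big)
 \le2\Lambda^{-1}k^{-1/8}\theta^{1/2},
\]
and the right side of \eqref{eq:Ilower} is at least
\[
 \frac{\theta^2}{\theta+k^{1/8}\theta^{3/2}}\ge\tfrac12k^{-1/8}\theta^{1/2}.
\]
In both cases $\Lambda\lesssim1$, with constants independent of $\Lambda$. This
is false if $C$ is large enough, which proves the claim.
\end{proof}

Fix $\Lambda$ as in Proposition~\ref{prop:bunch}. To an $(L,\tau)$-fan we
attach the parameters
\begin{equation}\label{eq:Nk}
 N=\frac{2S^2}{L\tau^2},\qquad k=\big\lceil(16\Lambda N)^{4/3}\big\rceil .
\end{equation}
We have $N\ge1$. For $L=1$ this holds because $\tau\le n\le S$. For $L\ge2$ it
is Solymosi's argument: two consecutive rays give $\tau^2$ distinct sums in
$(A+A)\times(A+A)$, all lying strictly between the two rays, so
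$(L-1)\tau^2\le S^2$. Consequently
\begin{equation}\label{eq:ksize}
 128N\le k\lesssim N^{4/3}.
\end{equation}

A \emph{sector} is the set of points of $(0,\infty)^2$ whose slopes lie in a
given interval. Sectors are closed under addition. So if the sets
$U_i\subset A\times A$ lie in pairwise disjoint sectors, then
\begin{equation}\label{eq:sectors}
 \sum_i|U_i+U_i|\le S^2 .
\end{equation}

\begin{corollary}\label{cor:fan}
Let $P$ be an $(L,\tau)$-fan, with $N$ and $k$ as in \eqref{eq:Nk}.
\begin{enumerate}
\item[(a)] If $L\ge k$, then $P$ has at least $L/(4k)$ subsets, called
\emph{cores}, which lie in pairwise disjoint sectors. Each core $U'$ lies on at
most $k$ rays and satisfies $|U'|\ge k\tau/2$ and
$\mn{U'}^2\lesssim N^{7/3}|U'|$.
\item[(b)] In all cases there is $P'\subset P$ with $|P'|\ge L\tau/8$ and
$\mn{P'}^2\lesssim N^{7/3}L\tau$.
\end{enumerate}
\end{corollary}

\begin{proof}
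(a) Form $\lfloor L/k\rfloor\ge L/(2k)$ disjoint bunches of $k$ consecutive
rays of $P$. By \eqref{eq:sectors}, at least half of the resulting
$(k,\tau)$-fans $U$ satisfy
\[
 |U+U|\le4kS^2/L=2Nk\tau^2\le k^{7/4}\tau^2/\Lambda .
\]
Apply Proposition~\ref{prop:bunch} to each of them, and use
$k^{7/4}\lesssim N^{7/3}$.

(b) If $L\ge k$, take the union of the cores and use \eqref{eq:orth}. If $L<k$,
then $S^2\le NL\tau^2\lesssim N^{7/3}n^2$, so $N^{7/3}\gtrsim n^{1/2}$ by
\eqref{eq:standing}. Take $P'=P$. By \eqref{eq:normset},
$\mn P^2\le\tau^{1/2}|P|\le n^{1/2}L\tau$, which suffices.
\end{proof}

\section{Counting coincidences between vector sums}\label{sec:collision}

For $B\subset A$ put
\[
 Q(B)=E_{16/7}(B)^7 .
\]

\begin{proposition}\label{prop:collision}
Let $B\subset A$ be nonempty, let $W\subset(0,\infty)$ be finite, and let
$D\ge1$ be an integer. Suppose that for every $a\in B$ there are at least $D$
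elements $u\in AA$ with $u/a\in W$. Then
\[
 Q(B)\lesssim S^{14}\,\Pi^4\,|W|^{8/3}D^{-6}.
\]
\end{proposition}

\begin{proof}
The ray of slope $\lambda$ contains $r_B(\lambda)$ points of $B\times B$. By
dyadic pigeonholing there is an $(L,\tau)$-fan $P\subset B\times B$ with
$E_{16/7}(B)\lesssim L\tau^{16/7}$. Let $N$ and $k$ be as in \eqref{eq:Nk}.
Then $Q(B)\lesssim(L\tau^2)^7\tau^2\ll S^{14}N^{-7}\tau^2$. Put
$\eta=D/\Pi\le1$. It suffices to prove
\begin{equation}\label{eq:goal}
 \tau^2\lesssim N^7\eta^{-4}|W|^{8/3}D^{-2}.
\end{equation}
Let $h=\lceil1/\eta\rceil$ and $K=hk$. By \eqref{eq:ksize},
\begin{equation}\label{eq:Ksize}
 128N\le\eta K\lesssim N^{4/3}.
\end{equation}

Suppose first that $L<4K$. Then
$n^{5/2}\le S^2\le NL\tau^2\lesssim N^{7/3}\eta^{-1}n^2$, so
$N^7\eta^{-3}\gtrsim n^{3/2}$. Since $|W|\ge D$, we also have
$\eta^{-1}|W|^{8/3}D^{-2}\ge\eta^{-1}D^{2/3}\ge\Pi^{2/3}\ge n^{2/3}$. As
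$\tau\le n$, this proves \eqref{eq:goal}. From now on assume $L\ge4K$.

\smallskip
\noindent\emph{Step 1: a union of cores.}
Order the cores of Corollary~\ref{cor:fan}(a) by slope, and form at least
$L/(8K)$ disjoint groups of $h$ consecutive cores. The groups lie in disjoint
sectors. By \eqref{eq:sectors}, the union $U$ of one of the groups satisfies
\begin{equation}\label{eq:UU}
 |U+U|\le8KS^2/L=4NK\tau^2 .
\end{equation}
The set $U$ lies on at most $K$ rays, and $|U|\ge K\tau/2$. By \eqref{eq:orth},
\begin{equation}\label{eq:Delta}
 \Delta:=\mn U^4/|U|^2\lesssim N^{14/3}.
\end{equation}
For $x,y\in U$ let $d(x,y)=\#\{s>0:sx,sy\in U\}$. By \eqref{eq:normset}, the
mean of $d(x,y)$ over $U^2$ is $\Delta$.

\smallskip
\noindent\emph{Step 2: weights.}
For each $a\in B$ fix a set $C_a\subset AA$ with $|C_a|=D$ and
$C_a/a\subset W$. For $x,y\in U$ with first coordinates $a,a'$, put
$F(x,y)=|C_a\cap C_{a'}|$. Each $u\in C_a\cap C_{a'}$ gives a representation
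$a/a'=(u/a')/(u/a)$, so
\begin{equation}\label{eq:F}
 F(x,y)\le\min\{D,\ r_W(a/a')\}.
\end{equation}
For $u\in AA$ let $e(u)$ be the number of points $(a,b)\in U$ with $u\in C_a$.
By Cauchy--Schwarz,
\[
 \sum_{x,y\in U}F(x,y)=\sum_{u\in AA}e(u)^2\ge\frac{(D|U|)^2}\Pi=\eta D|U|^2 .
\]
Let $\cG$ be the set of pairs $(x,y)\in U^2$ that lie on distinct rays and have
$d(x,y)\le4\Delta/\eta$. At most $\tau|U|\le2|U|^2/K\le\eta|U|^2/4$ pairs fail
the first condition. By Markov's inequality, at most $\eta|U|^2/4$ pairs fail
the second. Since $F\le D$,
\begin{equation}\label{eq:T}
 T:=\sum_{(x,y)\in\cG}F(x,y)\ge\tfrac12\eta D|U|^2\ge\tfrac18\eta DK^2\tau^2 .
\end{equation}

\smallskip
\noindent\emph{Step 3: there are many coincidences.}
By Cauchy--Schwarz,
\begin{equation}\label{eq:energy}
 \sum_{\substack{(x_1,x_2),(x_3,x_4)\in\cG\\ x_1+x_2=x_3+x_4}}
 F(x_1,x_2)F(x_3,x_4)\ge\frac{T^2}{|U+U|}.
\end{equation}
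Write $x_i=(a_i,\lambda_ia_i)$. If
$\{\lambda_1,\lambda_2\}=\{\lambda_3,\lambda_4\}$, then
$\{x_1,x_2\}=\{x_3,x_4\}$ by linear independence. These terms contribute at
most $2DT$. By \eqref{eq:T}, \eqref{eq:UU} and \eqref{eq:Ksize},
\[
 \frac T{|U+U|}\ge\frac{\eta KD}{32N}\ge4D .
\]
So $2DT$ is at most half of the right side of \eqref{eq:energy}. The total
$\Sigma$ of the terms with
$\{\lambda_1,\lambda_2\}\ne\{\lambda_3,\lambda_4\}$ therefore satisfies
\begin{equation}\label{eq:Sigmalower}
 \Sigma\ge\frac{T^2}{2|U+U|}\gg\frac{\eta^2D^2K^3\tau^2}N .
\end{equation}

\smallskip
\noindent\emph{Step 4: there are few coincidences.}
Fix slopes $\lambda_1\ne\lambda_2$ and $\lambda_3\ne\lambda_4$ with
$\{\lambda_1,\lambda_2\}\ne\{\lambda_3,\lambda_4\}$. There are at most $K^4$
choices. The slopes of $x_1+x_2$ and $x_3+x_4$ are $M_{12}(a_1/a_2)$ and
$M_{34}(a_3/a_4)$, where
\[
 M_{12}(t)=\frac{\lambda_1t+\lambda_2}{t+1},\qquad
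 M_{34}(t)=\frac{\lambda_3t+\lambda_4}{t+1}.
\]
So $x_1+x_2=x_3+x_4$ implies $a_3/a_4=\varphi(a_1/a_2)$, with
$\varphi=M_{34}^{-1}\circ M_{12}$. The maps $M_{12}$ and $M_{34}$ send
$\{0,\infty\}$ to the different sets $\{\lambda_1,\lambda_2\}$ and
$\{\lambda_3,\lambda_4\}$. Hence $\varphi(\{0,\infty\})\ne\{0,\infty\}$. This
includes the case in which the two pairs share one ray.

The pairs $(x_1,x_2)\in\cG$ on the chosen rays with a given ratio $a_1/a_2=t$
are all dilates of any one of them. By the definition of $\cG$ there are at most
$4\Delta/\eta$ such pairs. Each determines $(x_3,x_4)$, since
$\lambda_3\ne\lambda_4$. By \eqref{eq:F} and Lemma~\ref{lem:mobius}, the chosen
slopes contribute at most
\[
 \frac{4\Delta}\eta\sum_{t>0}r_W(t)r_W(\varphi(t))\ll\frac\Delta\eta|W|^{8/3}
\]
to $\Sigma$. Thus $\Sigma\ll K^4\Delta\eta^{-1}|W|^{8/3}$. Comparison with
\eqref{eq:Sigmalower} gives
\[
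 \tau^2\ll NK\Delta\,\eta^{-3}|W|^{8/3}D^{-2}.
\]
By \eqref{eq:Ksize} and \eqref{eq:Delta},
$NK\Delta\lesssim N^{1+4/3+14/3}\eta^{-1}=N^7\eta^{-1}$. This proves
\eqref{eq:goal}.
\end{proof}

\section{Constructing the set $W$}\label{sec:structure}

\begin{proposition}\label{prop:step}
Every nonempty $B\subset A$ has a subset $B'$ with $|B'|\gtrsim|B|$ and
\[
 Q(B')\lesssim\Big(\frac{S^2\Pi}{|B|^4}\Big)^{329/27}\,
 \frac{\Pi^4}{|B|^{4/3}}\;Q(B)^{7/9}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:reg} to $B$ with $\Psi=E_2$. Since $Q$ is monotone under
inclusion, we may replace $B$ by the resulting subset. Write $m=|B|$, $r=r_B$,
$E=E_2(B)$ and
\[
 N_0=S^2/E,\qquad\Theta=Q(B)/E^7 .
\]
Every element of $B$ now occurs in $\lesssim E/m$ multiplicative quadruples.
Hence
\begin{equation}\label{eq:deg}
 \sum_{a'\in B}r(a'/a)=\sum_{a'\in B}r(a/a')\lesssim E/m\qquad(a\in B).
\end{equation}

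\smallskip
\noindent\emph{Step 1: two dyadic levels.}
By dyadic pigeonholing there is an $(L,\tau)$-fan $P\subset B\times B$ with
$E\lesssim L\tau^2\le E$. Its parameter $N$ is $\lesssim N_0$. Take
$P'\subset P$ from Corollary~\ref{cor:fan}(b), and put
$\nu(s)=\#\{p\in P':sp\in P'\}$ for $s>0$. Then
\begin{equation}\label{eq:nu}
 \nu(s)\le r(s)^2,\qquad
 \sum_s\nu(s)\ge\frac{|P'|^2}L\gtrsim E,\qquad
 \sum_s\nu(s)^2=\mn{P'}^4\lesssim N_0^{14/3}\frac{E^2}{\tau^2}.
\end{equation}
For the middle estimate, note that $\sum_s\nu(s)$ counts the ordered pairs of
points of $P'$ on a common ray. Choose a dyadic $\sigma\ge1$ such that
\[
 R=\{s:\sigma\le r(s)<2\sigma\}\quad\text{satisfies}\quad
 \sum_{s\in R}\nu(s)\gtrsim E .
\]
We have $E\tau^{2/7}\lesssim L\tau^{16/7}\le E_{16/7}(B)$ and
$E\sigma^{2/7}\lesssim\sum_{s\in R}r(s)^{16/7}\le E_{16/7}(B)$. Thus
\begin{equation}\label{eq:Theta}
 \tau^2\lesssim\Theta,\qquad\sigma^2\lesssim\Theta .
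\end{equation}

Put $H=\sum_s\nu(s)r(s)$. By \eqref{eq:nu} and H\"older's inequality,
\[
 H\le\sum_s\nu(s)^{5/6}r(s)^{4/3}
 \le\Big(\sum_s\nu(s)^2\Big)^{5/12}E_{16/7}(B)^{7/12}
 \lesssim N_0^{35/18}\Big(\frac E\tau\Big)^{5/6}(\Theta E^7)^{1/12}.
\]
Using $\tau^{1/6}\lesssim\Theta^{1/12}$, we get
\begin{equation}\label{eq:Hbound}
 \frac{\tau H}{E^2}\lesssim N_0^{35/18}\,\Theta^{1/6}E^{-7/12}.
\end{equation}

\smallskip
\noindent\emph{Step 2: three maps with small fibres.}
Let
\[
 \Omega=\{(a,b,s,c):\ (a,b)\in P',\ (sa,sb)\in P',\ s\in R,\ c\in B\}.
\]
Then $mE\lesssim|\Omega|\le mE$. Define $\alpha,\beta:\Omega\to AA\times B$ by
\[
 \alpha(a,b,s,c)=(csa,\,a),\qquad\beta(a,b,s,c)=(csb,\,b).
\]
The first coordinates lie in $AA$ because $c$, $sa$ and $sb$ lie in $B$. For
both maps, the quotient of the two coordinates is $cs$.

We count the pairs of tuples $(a,b,s,c)$, $(a,b',s',c')$ with the same image
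under $\alpha$. They satisfy $c\,(sa)=c'\,(s'a)$, so there are at most $E$
choices for $(c,sa,c',s'a)$. Given the element $sa$, the condition
$r(s)\ge\sigma$ and \eqref{eq:deg} leave $\lesssim E/(m\sigma)$ choices for
$a$. This determines $s$ and $s'$. There are then at most
$r(s)r(s')\le4\sigma^2$ choices for $(b,b')$. So there are
$\lesssim\sigma E^2/m$ such pairs. The same bound holds for $\beta$.

Next, suppose that $(a,b,s,c)$ and $(a,b,s',c')$ have the same image under the
joint map $(\alpha,\beta)$. Put $t=s'/s=c/c'$. Given $t$, there are at most
$\nu(t)$ choices for the point $(sa,sb)$, at most $r(t)$ choices for $(c,c')$,
and at most $\tau$ choices for the point $(a,b)$ on the ray of $(sa,sb)$. So
there are at most $\tau H$ such pairs.

If a map on $\Omega$ has at most $M$ ordered pairs with equal images, then at
most a quarter of $\Omega$ lies in fibres of size greater than $4M/|\Omega|$.
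Discard these elements for each of the maps $\alpha$, $\beta$ and
$(\alpha,\beta)$. Then pigeonhole dyadically on the fibre sizes of $\alpha$ and
$\beta$. We obtain $\Omega'\subset\Omega$ with $|\Omega'|\gtrsim mE$, and
numbers
\[
 h_1,h_2\lesssim\frac{\sigma E}{m^2},\qquad h_3\lesssim\frac{\tau H}{mE},
\]
with the following property. For every $\omega\in\Omega'$, the fibres in
$\Omega$ of $\alpha$, $\beta$ and $(\alpha,\beta)$ through $\omega$ have sizes
in $[h_1,2h_1)$, $[h_2,2h_2)$ and $[1,h_3]$ respectively.

The rest of the argument is unchanged if the roles of $(a,\alpha)$ and
$(b,\beta)$ are exchanged. So we may assume $h_1\le h_2$. Put $D_0=E/h_1$.
Since $|\Omega|\le mE$,
\begin{equation}\label{eq:D0}
 |\alpha(\Omega')|\le mD_0,\qquad|\beta(\Omega')|\le mD_0,\qquad
 D_0\gtrsim\frac{m^2}\sigma\gtrsim\frac{m^2}{\Theta^{1/2}} .
\end{equation}

\smallskip
\noindent\emph{Step 3: the sets $W$ and $B'$.}
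Put $\rho=|\Omega'|/(2mD_0h_3)$. Let $W$ be the set of $w>0$ for which at least
$\rho$ pairs $(v,b)\in\beta(\Omega')$ satisfy $v/b=w$. By \eqref{eq:D0},
\begin{equation}\label{eq:W}
 |W|\le\frac{mD_0}\rho=\frac{2m^2D_0^2h_3}{|\Omega'|}
 \lesssim D_0^2\,\frac{\tau H}{E^2}.
\end{equation}
Consider the tuples $\omega=(a,b,s,c)\in\Omega'$ with $cs\notin W$. There are
at most $mD_0$ choices for $\alpha(\omega)$, and $\alpha(\omega)$ determines
$cs$. There are then at most $\rho$ choices for $\beta(\omega)$, and after that
at most $h_3$ choices for $\omega$. So there are at most
$mD_0\rho h_3=|\Omega'|/2$ such tuples. Hence
\[
 \Omega''=\{(a,b,s,c)\in\Omega':cs\in W\}\quad\text{satisfies}\quad
 |\Omega''|\gtrsim mE .
\]

Let $B'$ be the set of $a\in B$ that occur as the first entry of at least
$|\Omega''|/(2m)$ tuples of $\Omega''$. These elements account for at least
half of $\Omega''$. By \eqref{eq:deg}, any $a\in B$ is the first entry of at
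most $m\sum_{a'\in B}r(a'/a)\lesssim E$ tuples of $\Omega$. Therefore
$|B'|\gtrsim m$.

Fix $a\in B'$. It is the first entry of $\gtrsim E$ tuples of $\Omega''$, and
fewer than $2h_1$ of them give any one value of $u=csa$. So they give
$\gtrsim D_0$ distinct elements $u\in AA$, each with $u/a=cs\in W$. Thus $B'$
and $W$ satisfy the hypothesis of Proposition~\ref{prop:collision} with a
positive integer $D\gtrsim D_0$.

\smallskip
\noindent\emph{Step 4: conclusion.}
Use Proposition~\ref{prop:collision} and \eqref{eq:W}, and then
\eqref{eq:Hbound} and \eqref{eq:D0}:
\begin{align*}
 Q(B')&\lesssim S^{14}\,\Pi^4\Big(\frac{\tau H}{E^2}\Big)^{8/3}D_0^{-2/3}\\
 &\lesssim(N_0E)^7\,\Pi^4\cdot N_0^{140/27}\Theta^{4/9}E^{-14/9}
   \cdot\Theta^{1/3}m^{-4/3}\\
 &=N_0^{329/27}\,\Pi^4m^{-4/3}\,(\Theta E^7)^{7/9}.
\end{align*}
Finally, $\Theta E^7=Q(B)$, and $N_0\le S^2\Pi/m^4$ by \eqref{eq:CS}.
\end{proof}

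\section{Proof of Theorem~\ref{thm:main}}

We may assume that $|A|$ is large. Replacing $A$ by the set of positive
elements of $A$ or of $-A$ keeps at least a quarter of the elements, and
enlarges neither the sumset nor the product set. So assume
$A\subset(0,\infty)$, and define $n,S,\Pi$ as before.

If $S<n^{5/4}$, then \eqref{eq:sol} gives $\Pi\gtrsim n^{3/2}$, and
\[
 S^{658}\Pi^{491}=(S^2\Pi)^{329}\,\Pi^{162}\gtrsim n^{1316+243}=n^{1559}.
\]
This is stronger than \eqref{eq:main}. So we may assume \eqref{eq:standing}.
Put
\[
 G=\Big(\frac{S^2\Pi}{n^4}\Big)^{329/27}\frac{\Pi^4}{n^{4/3}} .
\]
By \eqref{eq:sol} and $\Pi\ge n$, we have $G\ge1$ for large $n$.

Fix a positive integer $J$, and write $\lesssim_J$ when the constants may
depend on $J$. Applying Proposition~\ref{prop:step} $J$ times gives sets
$A=B_0\supset B_1\supset\dots\supset B_J$ with
\[
 |B_i|\gtrsim_Jn,\qquad Q(B_{i+1})\lesssim_JG\,Q(B_i)^{7/9}.
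\]
We have $Q(A)\le(n^{9/7}n^2)^7=n^{23}$ and $\sum_{i\ge0}(7/9)^i=9/2$. Hence
\begin{equation}\label{eq:Qupper}
 Q(B_J)\lesssim_JG^{9/2}\,n^{23(7/9)^J}.
\end{equation}
On the other hand, H\"older's inequality gives
$E_2(B)\le E_1(B)^{2/9}E_{16/7}(B)^{7/9}$, that is,
$E_2(B)^9\le|B|^4Q(B)$. With \eqref{eq:CS} this yields
\begin{equation}\label{eq:Qlower}
 Q(B_J)\ge|B_J|^{32}/\Pi^9\gtrsim_Jn^{32}/\Pi^9 .
\end{equation}
Combine \eqref{eq:Qupper} and \eqref{eq:Qlower}, and take sixth powers:
\[
 \frac{n^{192}}{\Pi^{54}}\lesssim_JG^{27}n^{138(7/9)^J}
 =\Big(\frac{S^2\Pi}{n^4}\Big)^{329}\frac{\Pi^{108}}{n^{36}}\;n^{138(7/9)^J}.
\]
Since $329+108+54=491$ and $192+36+4\cdot329=1544$, this says that
\[
 S^{658}\,\Pi^{491}\gtrsim_Jn^{1544-138(7/9)^J}.
\]
Choose $J$ with $138(7/9)^J<\eps/2$, and absorb the logarithms into
$n^{\eps/2}$. This proves \eqref{eq:main}. The bound for
$\max\{|A+A|,|AA|\}$ follows because $658+491=1149$. \qed

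\begin{remark}
For $A\subset\R\setminus\{0\}$, Theorem~\ref{thm:main} also holds with $A/A$ in
place of $AA$. Put $\Pi=|A/A|$ and replace $AA$ by $A/A$ throughout. The
inequalities \eqref{eq:sol} and \eqref{eq:CS} remain true. In
Proposition~\ref{prop:step}, use $\alpha=(sa/c,\,a)$ and $\beta=(sb/c,\,b)$,
whose common quotient is $s/c$. All the counts are unchanged.
\end{remark}

\end{document}
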